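# Kottwitz–Viehmann varieties for all reductive groups in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a complete discretely valued field with algebraically closed residue field. We prove that its Kottwitz–Viehmann varieties are equidimensional, compute their dimension in terms of Artin conductors, and show that their irreducible components modulo the centralizer are counted by a weight multiplicity. The field may have equal or mixed characteristic, the residue characteristic is arbitrary, and both the group and the element may be wildly ramified.

## 1. Introduction

### 1.1. The main theorem

Let $F$ be a complete discretely valued field with integers $\mathcal O$, uniformizer $\varpi$, algebraically closed residue field $k$ and absolute Galois group $\Gamma$. Let $G$ be a connected reductive $F$-group; it is quasi-split. Let $T$ be the centralizer of a maximal split torus, $W_0$ the relative Weyl group, and $\Lambda=X_*(T)_\Gamma$. Let $K$ be the parahoric subgroup of a special vertex in the apartment of $T$. Then $G(F)$ is the disjoint union of the $Kt^\lambda K$, for $\lambda\in\Lambda$ dominant.

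For regular semisimple $\gamma\in G(F)$, the Kottwitz–Viehmann varieties [KV] are
$$X_\gamma^\lambda=\{gK: g^{-1}\gamma g\in Kt^\lambda K\},\qquad X_\gamma^{\le\lambda}=\{gK: g^{-1}\gamma g\in \overline{Kt^\lambda K}\}.$$
The group $S(F)$ acts on them, where $S=Z_G(\gamma)^\circ$.

Let $\kappa:G(F)\to\pi_1(G)_\Gamma$ be the Kottwitz map. The Newton cocharacter of $\gamma$ is the rational cocharacter $\omega\mapsto\operatorname{val}\omega(\gamma)$ of $S$, and $\nu_\gamma\in\Lambda_{\mathbb Q}$ is its dominant conjugate. Write $\operatorname{Art}(S)$ for the Artin conductor of $X^*(S)_{\mathbb Q}$, and put
$$d(\gamma)=\operatorname{val}\det(1-\operatorname{Ad}\gamma\mid \operatorname{Lie}G/\operatorname{Lie}S),\qquad \delta(\gamma)=\tfrac12\big(d(\gamma)-\operatorname{Art}(S)+\operatorname{Art}(T)\big).$$

Let $\rho$ be half the sum of the positive absolute roots. Let $\Psi$ be the reduced root system whose affine Weyl group is that of $G$. Let $m_{\lambda\mu}$ be the multiplicity of the weight $\mu$ in the irreducible representation of highest weight $\lambda$ of the complex semisimple Lie algebra with root system $\Psi^\vee$. For split $G$ this is the usual weight multiplicity for $\widehat G$.

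**Theorem A.** *For all $F$, $G$, $K$, $\gamma$, $\lambda$ as above:*

1. *$X_\gamma^\lambda$ is nonempty if and only if $\kappa(t^\lambda)=\kappa(\gamma)$ and $\nu_\gamma\le\lambda$. There is a smallest dominant $\lambda$ with these properties; call it $\mu$.*
2. *If they are nonempty, $X_\gamma^\lambda$ and $X_\gamma^{\le\lambda}$ are equidimensional of dimension $\langle\rho,\lambda\rangle+\delta(\gamma)$, and the first is dense in the second.*
3. *The number of $S(F)$-orbits of irreducible components of a nonempty $X_\gamma^\lambda$ is $m_{\lambda\mu}$.*

### 1.2. Previous results and what is new

Call $k$ *good for $W_0$* if $|W_0|$ is invertible in $k$.

* Chi [C1], building on Bouthier and Bouthier–Chi [Bo], proved the dimension formula and equidimensionality for split $G$ over $k((\varpi))$, with $k$ good for $W_0$. He conjectured (3) in that setting and proved it for split $\gamma$.
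* Chi [C2] computed the dimension of Witt vector affine Springer fibres for essentially tamely ramified groups, away from bad primes.
* He [H2] obtained nonemptiness and dimension by comparison with affine Deligne–Lusztig varieties. He allows mixed characteristic and non-split groups, with $k$ good for $W_0$.
* For split $G$ and $k$ good for $W_0$, He [H3] counted the orbits of *top-dimensional* components when $\nu_\gamma$ is integral. Shimada [Sh] did so for all $\gamma$, in equal and mixed characteristic, which proves Chi's conjecture.

To my knowledge, the following parts of Theorem A are new.

* Equidimensionality in mixed characteristic, already for split groups and large $p$.
* Equidimensionality and the component count for non-split groups, already over $\mathbb C((\varpi))$.
* The removal of all hypotheses on the residue characteristic and on ramification.

If $G$ is split and $S$ is tame, then $\operatorname{Art}(S)-\operatorname{Art}(T)$ is Chi's $c(\gamma)=\dim S-\operatorname{rank}_FS$. In general the conductor is needed. Take $F=\breve{\mathbb Q}_2$ and $\gamma\in GL_2(F)$ with $\gamma^2=-1$. Then $\mathcal O[\gamma]$ is a maximal order, so $X_\gamma^0$ is discrete. Here $d(\gamma)=\operatorname{Art}(S)=2$, whereas $(d(\gamma)-c(\gamma))/2=1/2$.

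### 1.3. Iwahori level

Let $I\subset K$ be an Iwahori subgroup attached to an alcove of the apartment, and put $\mathrm{Fl}=G(F)/I$. Let $\widetilde W=\Lambda\rtimes W_0=W_a\rtimes\Omega$ be the Iwahori–Weyl group, with simple reflections $\mathbb S$. For a locally closed finite union $A$ of $I$-double cosets, put
$$Y_A=Y_A(\gamma)=\{gI: g^{-1}\gamma g\in A\}.$$
We write $Y_w$ when $A=I\dot wI$, and $Y_{\le w}$ when $A$ is its closure.

An element $\xi\in\widetilde W$ has a Newton cocharacter $\nu_\xi$, defined by $\xi^n=t^{n\nu_\xi}$ for sufficiently divisible $n$. It is *straight* if $\ell(\xi)=\langle2\rho,\bar\nu_\xi\rangle$, where $\bar\nu_\xi$ is the dominant conjugate. We then call $b=[\xi]=(\kappa(\xi),\bar\nu_\xi)$ a *Newton class*, and write it $(\kappa(b),\nu_b)$. Its defect $\operatorname{def}(b)$ is the codimension of the fixed space of the linear part of $\xi$.

Let $\tau\in\Omega$, and let $J\subset\mathbb S$ be $\tau$-stable with $W_J$ finite. Let $w_J$ be its longest element and $P_J$ the corresponding parahoric.

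* $u\in W_J$ is *full* if its support meets every $\tau$-orbit in $J$.
* $u$ is *$\tau$-Coxeter* if it is a product of exactly one reflection from each orbit.
* $J$ is *very special* if $\ell(w_J)$ is maximal among all such $J$.

**Theorem B.** *Suppose that $\kappa(\gamma)=\kappa(\tau)$ and that $\nu_\gamma$ is central. For $u\in W_J$, the variety $Y_{u\tau}$ is nonempty, dense in $Y_{\le u\tau}$, and of pure dimension $\ell(u)+\delta(\gamma)+\frac12\operatorname{def}[\tau]$. If $J$ is very special and $u$ is full, then $S(F)$ is transitive on its irreducible components.*

For $u=w_J$, this describes the affine Springer fibre of $\gamma$ in $G(F)/P_J$.

Let $G'$ be the split adjoint group with root system $\Psi$ over an auxiliary field $\mathbb F_q((t))$ of large characteristic. The group $\widetilde W$ maps to its Iwahori–Weyl group, bijectively on each $W_a$-coset. Newton classes with given $\kappa$ correspond to the $\sigma$-conjugacy classes of $G'$ with the corresponding Kottwitz invariant [H1, §3]. Write $X_w(b)$ and $X_\lambda(b)$ for the affine Deligne–Lusztig varieties of $G'$, and $\mathbb J_b$ for the $\sigma$-centralizer.

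Let $b_w$ be the largest class with $X_w(b_w)\neq\emptyset$. Write $w=v_1t^{\lambda}v_2$, with $v_i\in W_0$ and $t^\lambda v_2$ minimal in $W_0w$, and put $\eta(w)=v_2v_1$. Following [MV], $w$ is *cordial* if $\ell(w)-\ell(\eta(w))=\langle2\rho,\nu_{b_w}\rangle-\operatorname{def}(b_w)$.

**Theorem C.** *The pair $b=(\kappa(\gamma),\nu_\gamma)$ is a Newton class. Let $\kappa(w)=\kappa(\gamma)$. Then $Y_w\neq\emptyset$ if and only if $X_w(b)\neq\emptyset$, and in that case*
$$\dim Y_w=\dim X_w(b)+\delta(\gamma)+\langle\rho,\nu_\gamma\rangle+\tfrac12\operatorname{def}(b).$$
*If moreover $w$ is cordial, then $Y_w$ has pure dimension $\frac12(\ell(w)+\ell(\eta(w)))+\delta(\gamma)$.*

The first part extends He's comparison theorem to all characteristics. I have not found the equidimensionality statement in the literature.

### 1.4. Method

The proof is local. In §3 we match the components of $Y_A$ with the components of a truncated fibre of the Steinberg map. This bounds the dimension of *every* component from below. The point of view is inspired by [GKM] and [BKV].

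Sections 4–6 prove Theorem B. They use an integral form of Steinberg's cross-section and a variant of the equidimensionality argument of Spaltenstein and Kazhdan–Lusztig [KL]. Coxeter elements at very special level also appear in [HZZ] and [Sh]. We use neither tame descent nor transitivity on the regular locus.

Section 7 follows He's comparison strategy [H2, H3]. The known theorems on affine Deligne–Lusztig varieties are inputs.

## 2. Preliminaries

### 2.1. Conventions

Varieties are reduced, and are replaced by their perfections if $\operatorname{char}k>0$. In mixed characteristic, $\mathrm{Fl}$ is the ind-projective Witt vector flag variety [BS]. The $\mathcal O$-points of a smooth $\mathcal O$-scheme are viewed as the limit of their Greenberg truncations. For lattices $L,L'$ in one vector space, $[L:L']$ is the relative length.

Let $I_n\subset I$ be the congruence subgroups. Let $S_0\supset S_1\supset\cdots$ be those of the connected Néron model of $S$, and define $T_0$ likewise. Let $\mathfrak i$ and $\mathfrak s$ be the Lie algebras of the integral models of $I$ and $S_0$. If $Z\subset G(F)$ is bounded and right $I_n$-stable, its Zariski-topological properties are those of $Z/I_n$, and we set
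$$\dim Z=\dim(Z/I_n)-\dim(I/I_n).$$

We use Hensel's lemma in the following form. Let $f$ be an analytic map between balls with $f(0)=0$, and let $m$ be large.

* If $df_0$ is surjective, then $f(\varpi^m\mathcal O^a)=df_0(\varpi^m\mathcal O^a)$.
* If $df_0$ is injective, then $f^{-1}(\varpi^m\mathcal O^b)=df_0^{-1}(\varpi^m\mathcal O^b)$ near $0$.

The bound on $m$ depends only on bounds for the coefficients of $f$ and for the elementary divisors of $df_0$. In particular it survives extension of $k$.

### 2.2. Quoted results

**(Q1) Deligne–Lusztig reduction.** Let $s\in\mathbb S$. If $\ell(sws)=\ell(w)$, then $Y_w\cong Y_{sws}$. If $\ell(sws)=\ell(w)-2$, then $Y_w$ is the disjoint union of a closed set, mapping onto $Y_{sws}$ with fibres $\mathbb A^1$, and an open set, mapping onto $Y_{sw}$ with fibres $\mathbb G_m$. All maps are $S(F)$-equivariant. The proof in [DL, Theorem 1.6] applies, because it only uses that $\gamma$ preserves relative positions. The same holds $\mathbb J_b$-equivariantly for $X_w(b)$.

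**(Q2) He–Nie** ([HN]; see [H1, Theorem 2.3]). By conjugations by simple reflections that do not increase the length, any $w$ can be brought to the form $u\xi$ with the following properties. The element $\xi$ is straight, $W_J$ is finite, $\xi J\xi^{-1}=J$, $\xi$ is minimal in $W_J\xi$, and $u\in W_J$. Shrinking $J$, we assume that the support of $u$ meets every $\xi$-orbit in $J$. We call such $u\xi$ *terminal*.

**(Q3)** [H1, Theorem 4.8 and its proof]. For $u\xi$ terminal, $X_{u\xi}(b)\neq\emptyset$ if and only if $b=[\xi]$. It is then a disjoint union of irreducible varieties of dimension $\ell(u)$, indexed by $\mathbb J_b/(\mathbb J_b\cap P_J)$.

**(Q4)** The variety $X_\lambda(b)$ is nonempty if and only if $\kappa(b)=\kappa(t^\lambda)$ and $\nu_b\le\lambda$ [RR, Ga]. In that case:

* its dimension is $\langle\rho,\lambda-\nu_b\rangle-\frac12\operatorname{def}(b)$ [GHKR, Vi];
* it has $m_{\lambda\lambda_b}$ orbits of top-dimensional components under $\mathbb J_b$, for a weight $\lambda_b$ depending only on $b$ [ZZ, Ni];
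* the stabilizer of each such component is a parahoric subgroup of $\mathbb J_b$ whose type $J$ has $\ell(w_J)$ maximal [HZZ, Theorem A and §2.2].

**(Q5) Chai–Yu–de Shalit** [CY]. If a finite Galois extension $E/F$ splits $S$, then
$$\operatorname{length}_{\mathcal O_E}\frac{X_*(S)\otimes\mathcal O_E}{\mathfrak s\otimes\mathcal O_E}=\tfrac12[E:F]\operatorname{Art}(S).$$

**(Q6)** If $\operatorname{char}k>0$, let $R$ be the valuation ring of $k((t^{\mathbb R}))$ and put $\mathcal O_R=W(R)\widehat\otimes_{W(k)}\mathcal O$. Then every $S$-torsor over $\mathcal O_R[1/\varpi]$ is trivial [An, Theorem 1.1 and its reformulation in §1].

If $\operatorname{char}k=0$, the same holds for $R=k[[t]]$ and $\mathcal O_R=R[[\varpi]]$. Indeed, $R((\varpi_E))$ is a principal ideal domain, and its unit group is the product of $E^\times$ and a uniquely divisible group. So the claim follows from $H^1(F,S)=0$.

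### 2.3. Finiteness and change of group

**Lemma 2.1.** *$Y_A$ is locally of finite type and is covered by the $S(F)$-translates of a bounded set. For $m$ large, $g^{-1}S_mg\subset I_1$ for all $gI\in Y_A$, and $Y_A(\gamma s)=Y_A(\gamma)$ for all $s\in S_m$.*

*Proof.* Let $E/F$ be a finite Galois extension splitting $S$. Let $U$ be the unipotent radical of a Borel subgroup containing $S_E$. For $\gamma'$ in a small neighbourhood $\gamma S_{m_0}$, the map $u\mapsto u^{-1}\gamma'u\gamma'^{-1}$ is an automorphism of the variety $U$, and its inverse is bounded uniformly in $\gamma'$.

By the Iwasawa decomposition, all points of all these $Y_A(\gamma')$ therefore lie at bounded distance from the apartment of $S_E$ in the extended building over $E$. Their projections to this apartment are Galois-fixed, and $S(F)$ acts cocompactly on its Galois-fixed part. So all the $Y_A(\gamma')$ lie in $S(F)Y_0$, for one bounded closed $S_0$-stable set $Y_0$.

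Only finitely many translates of $Y_0$ meet a given bounded set, which gives local finiteness. Since $Y_0$ is bounded and $S$ is commutative, $g^{-1}S_mg\subset I_1$ on all of $S(F)Y_0$ for $m$ large. The last assertion follows. ∎

Suppose $\kappa(w)=\kappa(\gamma)$. The group $S(F)/S_0=X_*(S)_\Gamma$ permutes the connected components of $\mathrm{Fl}$ transitively, and the stabilizer is the image of $X_*(S_{\rm sc})_\Gamma$. Each connected component maps homeomorphically onto one for $G_{\rm ad}$. Hence the dimensions of the components of $Y_w$, and the set of their $S(F)$-orbits, depend only on the images of $\gamma$ and $w$ for $G_{\rm ad}$. So does $\delta(\gamma)$.

We may therefore replace $G$ by $(T_{\rm sc}\times G_{\rm sc})/Z_{\rm sc}$, whose $F$-points surject onto $G_{\rm ad}(F)$. We may also treat the $F$-simple factors of $G_{\rm ad}$ separately.

## 3. Truncated fibres of the Steinberg map

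Let $G=(T_{\rm sc}\times G_{\rm sc})/Z_{\rm sc}$ and $r=\dim T$. Then $X^*(T)$ has a $\Gamma$-stable basis $\omega_1,\dots,\omega_r$, made of lifts of the fundamental weights and a basis of the characters of $G_{\bar F}$. Write $\sum\omega_j=\rho+\zeta$, with $\zeta$ a rational character of $G$.

The characters $\chi_j$ of the Weyl modules of highest weights $\omega_j$ define the Steinberg map
$$\chi:G(F)\to\mathfrak V=\prod_O F_O.$$
Here $O$ runs over the $\Gamma$-orbits in the basis, and $F_O$ is the corresponding extension of degree $|O|$. Centralizers of regular semisimple elements of $G$ are tori, and $H^1(F,\cdot)$ vanishes on tori. So a fibre of $\chi$ containing a regular semisimple element is a single $G(F)$-class [St2, §6].

For a Newton class $b$, define the lattice
$$\mathfrak L(b)=\{(y_j)\in\mathfrak V:\operatorname{val}y_j\ge\langle w_0\omega_j,\nu_b\rangle\text{ for all }j\}.$$
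It contains $\chi(h)$ whenever $\nu_h\le\nu_b$.

For $m$ large, $\chi$ maps $\gamma S_m$ isomorphically onto the ball
$$B=\chi(\gamma)+d\chi_\gamma(\varpi^m\mathfrak s).$$

**Lemma 3.1.** *If $\kappa(b)=\kappa(\gamma)$ and $B\subset\mathfrak L(b)$, then*
$$\operatorname{codim}_{\mathfrak L(b)}B=mr+d(\gamma)-\delta(\gamma)+\langle\rho,\nu_b\rangle-\tfrac12\operatorname{def}(b).$$

*Proof.* Let $\mathfrak L_0=\prod\mathcal O_{F_O}$. Over a splitting field $E$, the Jacobian of $\chi|_S$ with respect to $X_*(S)\otimes\mathcal O_E$ and $\mathcal O_E^r$ is
$$\pm e^{\rho+\zeta}\prod_{\alpha>0}(1-e^{-\alpha})$$
by [St2, §8]. Its valuation at $\gamma$ is $\frac12d(\gamma)+\langle\zeta,\nu_\gamma\rangle$.

By the conductor–discriminant formula, $\mathfrak L_0\otimes\mathcal O_E$ has colength $\frac12[E:F]\operatorname{Art}(T)$ in $\mathcal O_E^r$. With (Q5), this gives
$$[\mathfrak L_0:d\chi_\gamma(\varpi^m\mathfrak s)]=mr+\tfrac12\big(d(\gamma)+\operatorname{Art}(S)-\operatorname{Art}(T)\big)+\langle\zeta,\nu_\gamma\rangle.$$

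Put $\omega_O=\sum_{j\in O}\omega_j$. Since $F_O/F$ is totally ramified,
$$[\mathfrak L_0:\mathfrak L(b)]=\sum_O\lceil\langle\omega_O,w_0\nu_b\rangle\rceil=\langle\zeta-\rho,\nu_b\rangle+\sum_O\operatorname{frac}\langle\omega_O,-w_0\nu_b\rangle.$$
The noncentral $\omega_O$ lift the fundamental weights of $\Psi$, and the central ones contribute zero to the last sum. By Kottwitz's formula [Ko, Theorem 1.9.2], applied to the inverse class, that sum equals $\frac12\operatorname{def}(b)$. Subtract the two indices, using $\langle\zeta,\nu_b\rangle=\langle\zeta,\nu_\gamma\rangle$. ∎

Put $\mathcal T_A=A\cap\chi^{-1}(B)$. For an irreducible component $C$ of $Y_A$, put
$$\mathcal T(C)=\{g^{-1}\gamma sg: gI\in C,\ s\in S_m\}.$$

**Proposition 3.2.** *Let $m$ be large.*

(a) *The map $C\mapsto\mathcal T(C)$ is a bijection $S(F)\backslash\operatorname{Irr}Y_A\to\operatorname{Irr}\mathcal T_A$.*

(b) *Suppose that $A$ is irreducible, $\chi(A)\subset\mathfrak L(b)$ and $\kappa(b)=\kappa(\gamma)$. Then*
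$$\dim C=\dim(A/I)+\delta(\gamma)-\langle\rho,\nu_b\rangle+\tfrac12\operatorname{def}(b)+\big(\operatorname{codim}_{\mathfrak L(b)}B-\operatorname{codim}_A\mathcal T(C)\big),$$
*and the last bracket is nonnegative.*

*Proof.* Put $\Theta(g,s)=g^{-1}\gamma sg$. By Lemma 2.1, $\Theta$ maps $\{g:gI\in Y_A\}\times S_m$ onto $\mathcal T_A$. Since $\chi$ is injective on $\gamma S_m$, its fibres are exactly the $S(F)$-orbits in the first factor.

*Step 1: dimension of $\mathcal T(C)$.* Let $gI\in Y_A$ and $h=g^{-1}\gamma g$. The differential of $(i,s)\mapsto h^{-1}\Theta(gi,s)$ at the identity maps $\mathfrak i\oplus\mathfrak s$ onto the lattice
$$L_g=(1-\operatorname{Ad}h^{-1})\mathfrak i\oplus\operatorname{Ad}(g^{-1})\mathfrak s.$$
Intersecting with the centralizer of $h$, and projecting to the quotient by it, gives
$$[\mathfrak i:L_g]=d(\gamma)-e(g),\qquad\text{where } e(g)=[\mathfrak s:\operatorname{Lie}S\cap\operatorname{Ad}(g)\mathfrak i].$$

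Modulo $S(F)$, the element $g$ ranges over a bounded set. So Hensel's lemma applies uniformly in $g$, in étale coordinates on the integral models. For $m$ large it gives two facts.

* $h^{-1}\Theta(gI_m\times S_m)$ is the ball $\varpi^mL_g$. It is right $I_n$-stable, for some $n$ independent of $g$.
* $S_0/(S_0\cap gI_mg^{-1})$ has dimension $mr+e(g)$.

Thus $\mathcal T(C)/I_n$ is irreducible and constructible, being the image of an irreducible variety.

Let $\widetilde C\subset G(F)$ be the preimage of $C$. Consider the constructible correspondence
$$\{(gI_m,\Theta(g,s)I_n)\}\subset\widetilde C/I_m\times\mathcal T(C)/I_n.$$
Its fibre over $gI_m$ has dimension $(n-m)\dim G-d(\gamma)+e(g)$. Its fibre over $\Theta(g,s)I_n$ is a nonempty finite union of $S_0$-orbits, each of dimension $mr+e(g)$. Stratifying by the value of $e$, we get
$$\dim\mathcal T(C)=\dim C-mr-d(\gamma).\tag{3.1}$$

*Step 2: $\mathcal T(C)$ is closed in $\mathcal T_A$.* Let $R$ be as in (Q6). By constructibility it suffices to treat a map $\operatorname{Spec}R\to\mathcal T_A/I_n$ whose generic point lands in $\mathcal T(C)/I_n$. Lift it to $h\in G(\mathcal O_R[1/\varpi])$.

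By Hensel's lemma, $\chi(h)=\chi(\gamma s)$ for an $R$-point $s$ of $S_m$. The transporter from $\gamma s$ to $h$ is an $S$-torsor over $\mathcal O_R[1/\varpi]$. By (Q6), $h=g^{-1}\gamma sg$ for some $g\in G(\mathcal O_R[1/\varpi])$.

The description of the fibres of $\Theta$ remains true over algebraically closed extensions of $k$. So the generic point of $gI$ lies in a translate of $C$. Its special point lies in $Y_A$, hence in the same translate. Therefore the special point of $h$ lies in $\mathcal T(C)$.

*Step 3.* The finitely many sets $\mathcal T(C)$ are closed and irreducible, and they cover $\mathcal T_A$. An inclusion $\mathcal T(C)\subset\mathcal T(C')$ implies $C\subset S(F)C'$. This proves (a).

The formula in (b) follows from (3.1) and Lemma 3.1. The bracket is nonnegative because $\mathcal T_A/I_n$ is a fibre of the morphism $A/I_n\to\mathfrak L(b)/d\chi_\gamma(\varpi^m\mathfrak s)$. ∎

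## 4. Two finite-dimensional lemmas

Let $\mathsf G$ be an adjoint semisimple $k$-group. Let $\tau$ be an automorphism preserving a Borel subgroup $\mathsf B=\mathsf T\mathsf U$ and its maximal torus $\mathsf T$. The coset $\mathsf D=\mathsf G\tau\subset\operatorname{Aut}\mathsf G$ acts on the flag variety $\mathcal B$, and it changes relative positions by $\tau$. Let $y_0$ be the base point. Put
$$\mathsf D_u=\{g:\operatorname{pos}(y_0,gy_0)=u\},\qquad \mathcal Y_u(g)=\{y:\operatorname{pos}(y,gy)=u\},\qquad \mathcal B_g=\mathcal Y_1(g).$$
The set $\mathcal B_g$ is nonempty [St3, 7.2]. Call $g$ *regular* if it is finite.

Put $\mathsf N=\dim\mathcal B$ and $\mathsf n=\dim\mathsf G-\dim\mathsf T^\tau$. Spaltenstein's dimension formula holds in all characteristics ([Spa, II.10.15], with the Jordan decomposition). It says that the $\mathsf G$-class $\mathsf C$ of $g$ satisfies
$$\dim\mathsf C=\mathsf n-2\dim\mathcal B_g.\tag{4.1}$$

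For $t\in\mathsf T/(1-\tau)\mathsf T$, let $\mathsf B_t\subset\mathsf B\tau$ be its preimage. Then $\mathsf F_t=\mathsf G\times^{\mathsf B}\mathsf B_t$ is a smooth irreducible closed subvariety of $\{(g,y):gy=y\}$, of dimension $\mathsf n$.

**Lemma 4.1.** *Let $c$ be $\tau$-Coxeter.*

(a) *All elements of $\mathsf D_c$ are regular. The image of $\mathsf F_t$ in $\mathsf D$ contains exactly one regular class $\mathsf C_t$, and this class meets $\mathsf D_c$ in a nonempty closed subset of $\mathsf D_c$.*

(b) *$\dim\mathcal Y_u(g)\le\ell(u)+\dim\mathcal B_g$. The inequality is strict if $u$ is full and $g$ is not regular.*

(c) *If $c\le u$, then $\mathsf C_t\cap\overline{\mathsf D_u}$ is irreducible, and it is geometrically unibranch along $\mathsf C_t\cap\mathsf D_c$.*

*Proof.* Let $E_u$ and $E_{\le u}$ be the preimages of $\mathsf D_u$ and $\overline{\mathsf D_u}$ in $\mathsf F_t$. Stratify $\mathsf F_t$ by $v=\operatorname{pos}(y,y_0)$. The map $(g,y)\mapsto(y,gy_0)$ sends the stratum of $v$ onto
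$$\{(y,y'):\operatorname{pos}(y,y_0)=v,\ \operatorname{pos}(y,y')=\tau(v)\}.$$
It is smooth with irreducible fibres of dimension $\mathsf n-\mathsf N-\ell(v)$. Indeed, for fixed $y$ it is the projection from $\mathsf U\times(1-\tau)\mathsf T$ to $\mathsf U$, followed by the orbit map onto a Schubert cell.

The pairs $(y,y')$ with $\operatorname{pos}(y_0,y')=u$ lie in a product of two cells, of total dimension $\ell(v)+\ell(u)$. The generic relative position on that product is the Demazure product $v*u$. Therefore
$$\dim E_u\le\mathsf n-\mathsf N+\ell(u),\tag{4.2}$$
and the stratum of $v$ can attain this bound only if $v*u=\tau(v)$. That forces $\tau(v)=v$ and $vs<v$ for all $s$ in the support of $u$. For full $u$, it forces $v=w_0$.

On the open stratum $v=w_0$, the map $(g,y)\mapsto gy_0\in\mathcal B$ is smooth and surjective with irreducible fibres. So $E_{\le u}$ meets this stratum in an irreducible normal variety, Schubert varieties being normal. Every component of $E_{\le u}$ has codimension at most $\mathsf N-\ell(u)$ in $\mathsf F_t$. Hence $E_{\le u}$ is irreducible when $u$ is full.

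(a) Let $(g,y)\in E_c$. Following a minimal gallery from $y_0$ to $gy_0$ gives $\tau(v)=vc'$, with $c'$ a subword of $c$. A letter can be omitted only when it is a right descent of the current relative position.

Thus $c'\tau$ is conjugate to $\tau$. Suppose $c'\tau$ fixes a vector $z$ of the reflection representation. Then $z-\tau z$ is a combination of simple roots from distinct $\tau$-orbits, and its $\tau$-average is zero. So $z$ is fixed by both $\tau$ and $c'$. Comparing dimensions, $c'$ fixes every $\tau$-fixed vector. Some of these vectors are regular, so $c'=1$.

It follows that $\tau(v)=v$ and that every letter of $c$ is a descent of $v$. Hence $v=w_0$, and $E_c$ lies in the open stratum. So for $g\in\mathsf D_c$ the projective variety $\mathcal B_g$ lies in an affine cell, and is finite.

Since $E_c\neq\emptyset$, the image of $\mathsf F_t$ contains a regular class meeting $\mathsf D_c$. This image is closed and irreducible of dimension at most $\mathsf n$. By (4.1), any regular class in it is dense, hence unique. This proves (a).

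(b) Let $\mathsf C$ be the class of $g$. The invariant $t$ is locally constant on the projective variety $\mathcal B_g$. Choose $t$ such that the fibre of $\mathsf F_t$ over $g$ has dimension $\dim\mathcal B_g$. We have
$$\dim(\mathsf C\cap\mathsf D_u)+\mathsf N=\dim\mathsf C+\dim\mathcal Y_u(g).$$
By (4.1), the part of $E_u$ over $\mathsf C$ therefore has dimension $\mathsf n-\mathsf N+\dim\mathcal Y_u(g)-\dim\mathcal B_g$. Now apply (4.2).

A full $u$ dominates a $\tau$-Coxeter element. So the irreducible variety $E_{\le u}$ lies generically over $\mathsf C_t$, which gives strictness.

(c) Irreducibility follows from that of $E_{\le u}$. The preimage of $\mathsf C_t$ in $\mathsf F_t$ is a single $\mathsf G$-orbit, since all orbits in it have dimension $\mathsf n$. It is therefore finite étale over $\mathsf C_t$, with our convention on perfections. Finally, $E_{\le u}$ is normal along $E_c$, because $E_c$ lies in the open stratum. ∎

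**Lemma 4.2.** *If $\tau$ is transitive on the simple roots, then $\mathcal B_g$ is finite or an irreducible curve.*

*Proof.* Two distinct points of $\mathcal B_g$ are opposite, since their relative position is $\tau$-fixed. If there are two points, we may assume that $g$ preserves $\mathsf B$ and $\mathsf T$. Then $\mathcal B_g=\{y_0\}\sqcup\mathsf U^g$. As $\mathcal B_g$ is projective, it suffices to show that $\mathsf U^g$ injects into $\mathbb G_a$.

The Dynkin diagram is of type $A_1^j$ or $A_2^j$. Replacing $g$ by $g^j$ reduces us to one factor, and type $A_1$ is clear.

In type $A_2$, $g$ swaps the two simple root groups and scales the centre of $\mathsf U$. If the scalar is not $1$, then $\mathsf U^g$ injects into a line in $\mathsf U^{\rm ab}$. If it is $1$, and $x_\alpha(a)x_\beta(b)z$ is fixed with $z$ central, then $g$ swaps the first two factors and they commute. This forces $a=b=0$. ∎

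## 5. A Steinberg slice at very special level

Let $G$ be as in §3, with $G_{\rm ad}$ simple over $F$. Let $\Phi$ be the system of non-divisible relative roots, of rank $l$ and Coxeter number $\mathsf h$.

We recall a standard picture [St1]. Fix a positive system $\Phi^+$ and a bipartite Coxeter element $\bar w$. There is a partition $\Phi=\bigsqcup_{j\in\mathbb Z/2\mathsf h}R_j$ with $\bar wR_j=R_{j+2}$, in which any $\mathsf h$ consecutive parts form a positive system. Writing $R_{[i,j]}=R_i\cup\dots\cup R_j$, we have
$$\Phi^+=R_{[0,\mathsf h-1]},\qquad \Phi^+\cap\bar w\Phi^-=R_{[0,1]}.$$

**Lemma 5.1.** *Let $\tau\in\Omega$ and let $J$ be very special. There are a $\tau$-Coxeter element $c\in W_J$ and a positive system $\Phi^+$ such that:*

* *the linear part $\bar w$ of $w=c\tau$ is a bipartite Coxeter element for $\Phi^+$;*
* *the unique fixed point $x$ of $w$ in the reduced apartment has type $J$;*
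* *the base alcove is the alcove at $x$ determined by $\Phi^+$.*

*Proof.* Let $l_\tau$ be the dimension of the fixed space of $\tau$ in the reduced apartment. Then $\tau$ has $l_\tau+1$ orbits on $\mathbb S$.

First take any $w\in W_a\tau$ whose linear part is conjugate to a Coxeter element. Let $x$ be its fixed point, and choose $\Phi^+$ making $\bar w$ bipartite. After conjugation by $W_a$, the alcove at $x$ determined by $\Phi^+$ is the base alcove. Then $w=c\tau$ with $c\in W_{J'}$, where $J'$ is the type of $x$, and $J'$ is $\tau$-stable.

Let $\Phi_x\subset\Phi$ correspond to the walls through $x$. It is $\bar w$-stable, so
$$\ell(c)=|\Phi_x\cap R_{[0,1]}|=2\ell(w_{J'})/\mathsf h.$$
List $R_{[0,1]}=\{\beta_1,\dots,\beta_l\}$ in the order of a minimal gallery of Weyl chambers. Then $\bar w=s_{\beta_l}\cdots s_{\beta_1}$, and the linear part of $c$ is the subproduct over the $\beta_i\in\Phi_x$. So the linear part of $\tau$ is a product of $l-\ell(c)$ reflections, whence $\ell(c)\le l_\tau$.

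Since $w$ has only one fixed point, the support of $c$ meets at least $l_\tau$ orbits. As $J'$ has at most $l_\tau$ orbits, $c$ is $\tau$-Coxeter in $W_{J'}$ and $2\ell(w_{J'})=\mathsf hl_\tau$. If $l_\tau=0$, then $J=J'=\emptyset$ and we are done.

Otherwise, decompose $J=\bigsqcup J_i$ into $\tau$-orbits of connected components. Let $l_i$ be the number of $\tau$-orbits in $J_i$. A $\tau$-Coxeter element times $\tau$ has the eigenvalue $e^{2\pi\sqrt{-1}/\mathsf h_i}$, where $\mathsf h_i=2\ell(w_{J_i})/l_i$ is the twisted Coxeter number [Spr, §7]. (For $j$ cyclically permuted components, take $j$-th roots of the eigenvalues on one component.)

An eigenvalue of an element of $W_0$ has order at most $\mathsf h$, and order $\mathsf h$ occurs only for conjugates of Coxeter elements [Spr, 3.4 and 4.2]. So $2\ell(w_J)=\sum\mathsf h_il_i\le\mathsf hl_\tau$. Equality holds because $J$ is very special.

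Thus, for a $\tau$-Coxeter $c\in W_J$, the linear part of $c\tau$ is conjugate to a Coxeter element. Its fixed point is the barycentre of the facet of $J$. Apply the first part of the proof to $c\tau$; the conjugating element now lies in $W_J$. ∎

Fix these data and put $P=P_J$. Let $P_\epsilon$ and $U_{a,\epsilon}$, for $\epsilon\ge0$, be the Moy–Prasad subgroups at $x$. The torus $T$ is induced, so $[P_\epsilon,P_{\epsilon'}]\subset P_{\epsilon+\epsilon'}$ without any tameness assumption [KP, §13.2].

For $j-i<\mathsf h$, the product $U_{[i,j],\epsilon}$ of the $U_{a,\epsilon}$ with $a\in R_{[i,j]}$ is a group. Define
$$N_w=T_0\dot w,\qquad \Sigma=U_{[0,1],0}\,N_w\subset I\dot w.$$

**Lemma 5.2.** *Every element of $I\dot wI$ is $I$-conjugate to an element of $\Sigma$.*

*Proof.* It is conjugate to an element of $I\dot w=P_{0+}U_{[0,\mathsf h-1],0}N_w$. Let $j\ge2$, $u\in U_{[0,j-1],0}$, $u_j\in U_{[j,j],0}$ and $n\in N_w$. Then $uu_jn$ is $I$-conjugate to
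$$(n^{-1}u_jn)un\in U_{[0,j-1],0}N_w.$$
By descending induction on $j$, we may assume that our element lies in $P_{0+}\Sigma$.

Suppose it lies in $P_\epsilon\sigma$, with $\epsilon>0$ and $\sigma\in\Sigma$. In the abelian group $V=P_\epsilon/P_{\epsilon+}$, let $V_T$ be the image of the torus part. Let $V_{[i,j]}$ be generated by the images of the $U_{a,\epsilon}$ with $a\in R_{[i,j]}$. Put
$$V'=(1-\operatorname{Ad}\sigma)V+V_{[0,1]}+V_T.$$

If $i\le0$, $j\ge1$ and $j-i<\mathsf h$, then $U_{[0,1],0}$ normalizes $U_{[i,j],\epsilon}$. Hence $\operatorname{Ad}(\sigma)^{-1}V_{[i,j]}=V_{[i-2,j-2]}$, and so
$$V_{[i,j]}\subset V'\iff V_{[i-2,j-2]}\subset V'.$$
Taking $j=1$ and decreasing $i$ gives $V_{[-\mathsf h,1]}\subset V'$. Taking $i=0$ and increasing $j$ then gives $V_{[0,\mathsf h-1]}\subset V'$.

So $V'=V$. This means that our element is $P_\epsilon$-conjugate to an element of $P_{\epsilon+}\Sigma$. The successive conjugations converge, and $\Sigma$ is $\varpi$-adically closed. ∎

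**Lemma 5.3.** *Suppose that $\kappa(\gamma)=\kappa(\tau)$ and that $\nu_\gamma$ is central. Then $\Sigma$ contains a conjugate of $\gamma$. For $m$ large, $\Sigma\cap\chi^{-1}(B)$ is irreducible, and its codimension in $\Sigma$ is $\operatorname{codim}_{\mathfrak L[\tau]}B$.*

*Proof.* We use the parametrizations of [BT, 4.1–4.2]. Either $U_a(F)=F_a$ is a field, or
$$U_a(F)=\{(u,v)\in F_a^2:\operatorname{Nm}u=\operatorname{Tr}v\}$$
for a separable quadratic extension $F_a/F_a'$. The second case occurs only for restrictions of scalars of odd unitary groups.

Put $q_a=\mathrm{id}$ in the first case and $q_a(u,v)=v$ in the second. By the definition of the Chevalley–Steinberg valuation, $U_{a,0}=q_a^{-1}(L_a)$ for a fractional ideal $L_a$. Let
$$q=\prod_i q_{\beta_i}:U_{[0,1],0}\to L=\prod_i L_{\beta_i}.$$

*Step 1: $q$ is flat and surjective.* In the second case, split $\operatorname{Tr}:L_a\to\operatorname{Tr}(L_a)$ and rescale. Then $q_a$ becomes the product of an identity map and $\operatorname{Nm}:\mathcal O_{F_a}\to\mathcal O_{F_a'}$.

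The norm preserves normalized valuations and is a surjective homomorphism on units. So modulo the $n$-th power of a uniformizer of $F'_a$, it is a map $\mathbb A^{2n}\to\mathbb A^n$ all of whose fibres have dimension $n$. Such a map is flat.

*Step 2: the form of $\chi$ on $\Sigma$.* Write $\chi=(\det,\chi')$, where $\det$ collects the one-dimensional characters. Let $\mathfrak L'$ be the factor of $\mathfrak L[\tau]$ belonging to $\chi'$. We claim that
$$\chi'(un)=\psi_n(q(u)),$$
where $(n,y)\mapsto(n,\psi_n(y))$ is an isomorphism $N_w\times L\to N_w\times\mathfrak L'$ of smooth $\mathcal O$-schemes. By [BT, 1.7.6], it suffices to have an isomorphism of generic fibres that is bijective on integral points.

Choose $t\in T(\bar F)$ moving the Chevalley origin to $x$. For $n\in N_w$ we have $t^{-1}nt=zn_0$. Here $z$ is central with $\operatorname{val}\omega_j(z)=\langle\omega_j,\nu_\tau\rangle$, and $n_0$ is an integral representative of $\bar w$ in the simply connected Chevalley group.

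An $F$-point $u$ of $\prod U_{\beta_i}$ lies in $U_{[0,1],0}$ exactly when the $q$-coordinates of $t^{-1}ut$ are integral. So it suffices to prove the following in the Chevalley group: the fundamental characters of $un_0$ are obtained from the $q$-coordinates of $u$ by an automorphism of affine space, which is integral with integral inverse when $n_0$ is integral.

Outside the odd unitary case, $\bar w$ is a Coxeter element of the absolute Weyl group. The assertion is then Steinberg's cross-section theorem [St2, 7.9], applied over $\bar F$ and over $k$.

In the odd unitary case we compute in each factor $SL_{2e+1}$. Up to a diagonal matrix, which has unit entries when $n_0$ is integral, $un_0$ is a product of the following blocks in some order. There is one block $\left(\begin{smallmatrix}c_j&-1\\1&0\end{smallmatrix}\right)$ in positions $j,j+1$ for each $j\neq e,e+1$. There is also one block
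$$\begin{pmatrix}c_e&-a&1\\a'&-1&0\\1&0&0\end{pmatrix}$$
in positions $e,e+1,e+2$. Put $c_{e+1}=aa'-c_e$ and $c_0=c_{2e+1}=1$. Up to signs, $c_1,\dots,c_{2e}$ are the $q$-coordinates.

The blocks involve disjoint sets of simple roots. So a principal minor of the product is the product of the corresponding principal minors of the blocks. For $j\le e$, the only index sets of size $j$ that contribute are $[1,j]$ and $[1,j-1]\cup\{e+1\}$. For $j>e$, they are $[1,j]$ and $[1,j+1]\setminus\{e+1\}$. Hence
$$\chi_j=\alpha_jc_j+\alpha_j'c_{j-1}\quad(j\le e),\qquad \chi_j=\alpha_jc_j+\alpha'_jc_{j+1}\quad(j>e).$$
The coefficients are, up to sign, products of entries of the diagonal matrix. This system is triangular, and the claim follows.

*Step 3.* The set $\det(N_w)\times\mathfrak L'$ is open in $\mathfrak L[\tau]$ and contains $B$. The map $\det$ on $N_w$ is a trivial bundle over its image, with connected fibre $T_{{\rm sc},0}$. So the preimage $D\subset N_w\times L$ of $B$ is irreducible, of codimension $\operatorname{codim}_{\mathfrak L[\tau]}B$.

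By Step 1, $\Sigma\cap\chi^{-1}(B)$ is faithfully flat over $D$. It therefore has the asserted codimension and contains a point over $\chi(\gamma)$. Moreover, all its generic points lie over the generic point of $D$.

The connected group $T_0$ acts on $\Sigma\cap\chi^{-1}(B)$ by conjugation, and it preserves each component. So irreducibility follows if each geometric fibre over $D$ lies in one $T_0$-orbit.

Only the odd unitary case needs an argument. There a fibre is an orbit of the norm-one group of $F_a/F_a'$, acting by $(u,v)\mapsto(su,v)$ on the unique multipliable $\beta_i$. This action is conjugation by $\operatorname{diag}(s,\dots,s,1,s,\dots,s)^{\pm1}$, which centralizes $N_w$ and the other $U_{\beta_i}$. This element is bounded in the induced torus $T_{\rm ad}$, so it lifts to $T_0$. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *$Y_\tau$ is equidimensional.*

*Proof.* The variety $Y_\tau$ is the fixed locus of $\phi(gI)=\gamma g\dot\tau^{-1}I$. The map $\phi$ changes relative positions by $\tau$. It suffices to compare the local dimensions at two fixed points $y\neq y'$ in one connected component of $\mathrm{Fl}$.

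Their relative position $v\in W_a$ is $\tau$-fixed. Let $J_1$ be a $\tau$-orbit of left descents of $v$. Then $W_{J_1}$ is finite, and $v=w_{J_1}v'$ with lengths adding. The unique intermediate point is again $\phi$-fixed. By induction we may assume that $v=w_{J_1}$. By Lemma 4.2, the fixed set $Z$ in the $J_1$-residue containing $y$ and $y'$ is finite or an irreducible curve.

Let $C$ be a component of $Y_\tau$ through $y$. The pairs $(y_1,y_2)$ with $y_1\in C$ and $\operatorname{pos}(y_1,y_2)=v$ form a smooth bundle over $C$, of relative dimension $\ell(v)$. The map $\phi$ acts on its fibres, and the fixed locus is locally cut out by $\ell(v)$ equations. So a component $C'$ of that locus through $(y,y')$ has dimension at least $\dim C$.

If the second projection $C'\to Y_\tau$ is generically finite onto its image, then $\dim_{y'}Y_\tau\ge\dim C$. Otherwise its fibre through $(y,y')$ is infinite, so $C\cap Z$ is infinite. Then $Z\subset C$, and $y'\in C$.

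In both cases $\dim_{y'}Y_\tau\ge\dim C$. The lemma follows by symmetry. ∎

By §2.3, we may assume that $G$ is as in §5. Put $d_0=\delta(\gamma)+\frac12\operatorname{def}[\tau]$.

For any $J$ as in the theorem, let $Y^J=\{gP_J:g^{-1}\gamma g\in P_J\dot\tau\}$. Let $\mathsf G$ be the adjoint group of the reductive quotient of $P_J$. Conjugation gives a map $\pi:P_J\dot\tau\to\mathsf D$. The fibre of $Y_{u\tau}\to Y^J$ over $gP_J$ is $\mathcal Y_u(\pi(g^{-1}\gamma g))$. In particular, $Y_\tau\to Y^J$ is proper and surjective.

**Lower bound.** Elements of $P_J\dot\tau$ have Newton point $\nu_\tau$, so $\chi(P_J\dot\tau)\subset\mathfrak L[\tau]$. By Proposition 3.2(b),
$$\text{every component of }Y_{\le u\tau}\text{ has dimension at least }\ell(u)+d_0.\tag{6.1}$$

**The case $u=1$.** Choose a very special $J$, and let $w=c\tau$ be as in §5. By Lemma 5.3, there is $\sigma=g^{-1}\gamma g\in\Sigma$.

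Under a morphism from an irreducible variety to a smooth one, the preimage of an irreducible subvariety of codimension $j$ has all its components of codimension at most $j$. Apply this to truncations of $\Sigma\to P_J\dot\tau$. By Lemma 5.3, every component of $\mathcal T_{P_J\dot\tau}$ through $\sigma$ has codimension at least $\operatorname{codim}_{\mathfrak L[\tau]}B$.

Now $Y_{P_J\dot\tau}$ is a $P_J/I$-bundle over $Y^J$. So Proposition 3.2(b) gives $\dim_{gP_J}Y^J\le d_0$.

By Lemma 4.1(a), the fibre of $Y_\tau$ over $gP_J$ is finite and nonempty. So $Y_\tau$ has a point of local dimension at most $d_0$. By Lemma 6.1 and (6.1), it has pure dimension $d_0$.

**General $u$.** Let $J$ be arbitrary again. The locus in $Y^J$ over which $Y_\tau$ has $j$-dimensional fibres has dimension at most $d_0-j$. So Lemma 4.1(b) gives $\dim Y_{u\tau}\le\ell(u)+d_0$.

Since $Y_{\le u\tau}\supset Y_\tau\neq\emptyset$, this bound and (6.1) prove the first assertion of Theorem B. For full $u$, the strict inequality in Lemma 4.1(b) also shows that $\pi(g^{-1}\gamma g)$ is regular at the generic point of every component.

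**Transitivity for $\tau$-Coxeter elements.** Let $J$ be very special and let $w$ be as in §5. By Lemma 5.2, $\mathcal T_{I\dot wI}$ is the image of $I\times(\Sigma\cap\chi^{-1}(B))$ under conjugation. By Lemma 5.3 it is irreducible. By Proposition 3.2(a), $S(F)$ is transitive on $\operatorname{Irr}Y_w$.

Any two elements $c\tau$ with $c$ $\tau$-Coxeter are related by length-preserving conjugations by simple reflections [Lu, (1.8)]. So by (Q1), transitivity holds for all of them.

**Transitivity for full $u$.** Choose a $\tau$-Coxeter $c\le u$. Take $m$ large and restrict $\pi$ to $\mathcal T=\mathcal T_{P_J\dot\tau}$. We know that $\pi^{-1}(\mathsf D_c)$ is irreducible. By Proposition 3.2(a), it suffices to show that $\pi^{-1}(\overline{\mathsf D_u})$ is irreducible.

The invariant $t\in\mathsf T/(1-\tau)\mathsf T$ defines an $S(F)$-invariant morphism on $Y_\tau$. It takes finitely many values, since $Y_\tau$ is covered by the translates of a projective variety. By Lemma 2.1, $\pi(g^{-1}\gamma sg)$ does not depend on $s\in S_m$. So $\pi(\mathcal T)$ contains only finitely many regular classes.

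By Lemma 4.1(a), these classes partition $\pi^{-1}(\mathsf D_c)$ into nonempty closed subsets. Hence there is just one of them, say $\mathsf C$. Put
$$Z_c=\mathsf C\cap\mathsf D_c,\qquad Z_u=\mathsf C\cap\overline{\mathsf D_u}.$$
By the regularity of generic points noted above, $\pi^{-1}(Z_u)$ is dense in $\pi^{-1}(\overline{\mathsf D_u})$.

The map $\pi^{-1}(\mathsf C)\to\mathsf C$ is $P_J$-equivariant with homogeneous base. Let $\mathcal F$ be one fibre and $P'$ the stabilizer of its base point. Then
$$\widehat{\mathsf C}=P_J\times^{P'}\operatorname{Irr}\mathcal F$$
is a finite étale cover of $\mathsf C$. For locally closed $Z\subset\mathsf C$, the components of $\pi^{-1}(Z)$ correspond to those of $\widehat{\mathsf C}|_Z$. Indeed, both sets are $(\operatorname{Irr}\widetilde Z\times\operatorname{Irr}\mathcal F)/P'$, where $\widetilde Z\subset P_J$ is the preimage of $Z$.

Thus $\widehat{\mathsf C}|_{Z_c}$ is irreducible. By Lemma 4.1(c), $Z_u$ is irreducible, so every component of $\widehat{\mathsf C}|_{Z_u}$ surjects onto it. By the same lemma, $Z_u$ is geometrically unibranch along $Z_c$, so distinct components are disjoint over $Z_c$. Hence there is only one component. This proves Theorem B. ∎

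## 7. Proofs of Theorems A and C

The next lemma is the Hodge–Newton decomposition of [H2]. We include a proof because we need it in all characteristics.

**Lemma 7.1.** *Let $w=u\xi$ be terminal, and let $M$ be the centralizer of $\nu_\xi$. Then $\xi$ has length zero for $M$, and $J$ consists of simple reflections for $M$. If $Y_w\neq\emptyset$, then $(\kappa(\gamma),\nu_\gamma)=[\xi]$.*

*Conversely, suppose $(\kappa(\gamma),\nu_\gamma)=[\xi]$. After conjugation, $\gamma$ lies in $M(F)$ and satisfies the hypotheses of Theorem B for $(M,\xi)$, and $Y_w^G(\gamma)=Y_w^M(\gamma)$.*

*Proof.* A power of $\xi$ is a translation that centralizes $J$. So the roots of $J$ vanish on $\nu_\xi$.

Let $U$ and $\bar U$ be generated by the root groups on which $\nu_\xi$ is positive and negative, respectively. Write $I=I_UI_MI_{\bar U}$. The determinant of $\dot\xi$ on $\operatorname{Lie}U$ has valuation $\langle2\rho,\bar\nu_\xi\rangle=\ell(\xi)$. So all $\ell(\xi)$ positive affine roots made negative by $\xi^{-1}$ belong to $U$.

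Hence $\xi$ normalizes $I_M$. Moreover, the groups
$$U_j=\dot\xi^jI_U\dot\xi^{-j},\qquad \bar U_j=\dot\xi^{-j}I_{\bar U}\dot\xi^j$$
decrease to $1$. The group $P_J\cap M(F)$ normalizes all of them. So conjugation by any $a\in I_M\dot wI_M$ maps $U_j$ to $U_{j+1}$, and conjugation by $a^{-1}$ maps $\bar U_j$ to $\bar U_{j+1}$.

An element of $I\dot wI$ is $I$-conjugate to one of the form $na\bar n$, with $n\in U_0$, $\bar n\in\bar U_0$ and $a\in I_M\dot wI_M$. If $n\in U_j$, then
$$\bar nn\in I\cap\dot\xi^jI\dot\xi^{-j}=U_jI_M\bar U_0.$$
So the conjugate $a\bar nn$ has the same form, with its first factor in $U_{j+1}$. Passing to the limit removes $n$. Repeated use of $a\bar n\sim\bar na=a(a^{-1}\bar na)$ then removes $\bar n$.

So every element of $I\dot wI$ is $I$-conjugate into $I_M\dot wI_M$. The elements of this set have Newton cocharacter exactly $\nu_\xi$. This proves the first part.

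For the converse, conjugate $\gamma$ so that its Newton cocharacter is $\nu_\xi$. Then $S\subset M$. The difference $\kappa_M(\gamma)-\kappa_M(\xi)$ is a torsion element of $\ker(\pi_1(M)_\Gamma\to\pi_1(G)_\Gamma)$. This kernel is free on the $\Gamma$-orbits of simple coroots outside $M$, for a positive system making $M$ standard. So the difference vanishes.

Every point of $Y_w^G(\gamma)$ has a representative $g$ with $g^{-1}\gamma g\in I_M\dot wI_M$. Such a $g$ centralizes $\nu_\xi$, so it lies in $M(F)$. Thus $Y_w^G(\gamma)=Y_w^M(\gamma)$ under the closed embedding $\mathrm{Fl}_M\subset\mathrm{Fl}_G$. ∎

In the situation of Lemma 7.1 we have $\delta^M(\gamma)=\delta^G(\gamma)+\langle\rho,\nu_\gamma\rangle$. By Theorem B, $Y_{u\xi}$ is therefore nonempty exactly when $[\xi]=b:=(\kappa(\gamma),\nu_\gamma)$. In that case
$$\dim Y_{u\xi}=\ell(u)+d_1,\qquad\text{where } d_1=\delta(\gamma)+\langle\rho,\nu_\gamma\rangle+\tfrac12\operatorname{def}(b).\tag{7.1}$$

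### Proof of Theorem C

Apply (Q1) and (Q2) inductively to $w$. We obtain finitely many terminal elements $u_i\xi_i$ and integers $n_i\ge0$, depending only on $w$ and the choices made in $\widetilde W$, with the following property. The variety $Y_w$ is a disjoint union of locally closed $S(F)$-stable pieces. The $i$-th piece maps onto $Y_{u_i\xi_i}$ by a composite of $n_i$ equivariant fibrations with fibres $\mathbb A^1$ or $\mathbb G_m$. The variety $X_w(b')$ has a decomposition with the same data, for every $b'$.

Since $\gamma$ lies in some $I\dot wI$, Lemma 7.1 shows that $b$ is a Newton class. By (Q3) and (7.1), corresponding pieces of $Y_w$ and $X_w(b)$ are simultaneously nonempty, and their dimensions differ by $d_1$. This gives the nonemptiness criterion and the dimension formula.

Pass to the group of §3. By what we have just proved, regular semisimple elements of $I\dot wI$ have Newton point at most $\nu_{b_w}$. They are $\varpi$-adically dense, so $\chi(I\dot wI)\subset\mathfrak L(b_w)$. By Proposition 3.2(b), every component of $Y_w$ has dimension at least
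$$\ell(w)+\delta(\gamma)-\langle\rho,\nu_{b_w}\rangle+\tfrac12\operatorname{def}(b_w).$$
For cordial $w$, this equals $\frac12(\ell(w)+\ell(\eta(w)))+\delta(\gamma)$. The reverse inequality follows from the dimension formula and He's bound [H1, §10],
$$\dim X_w(b)\le\tfrac12\big(\ell(w)+\ell(\eta(w))-\operatorname{def}(b)\big)-\langle\rho,\nu_b\rangle.\qquad∎$$

### Proof of Theorem A

We may assume that $\kappa(t^\lambda)=\kappa(\gamma)$ and that $G$ is as in §3. The preimage of $X_\gamma^\lambda$ in $\mathrm{Fl}$ is a $K/I$-bundle over it. It is the union of the $Y_w$ with $w\in W_0t^\lambda W_0$. The same holds for $X_\lambda(b)$. So Theorem C and (Q4) give the nonemptiness criterion, and
$$\dim X_\gamma^\lambda=\langle\rho,\lambda-\nu_\gamma\rangle-\tfrac12\operatorname{def}(b)+d_1=\langle\rho,\lambda\rangle+\delta(\gamma).$$

By (Q4), the nonemptiness criterion is also equivalent to $m_{\lambda\lambda_b}\neq0$. So the smallest $\lambda$ satisfying it exists, and it is the dominant conjugate $\mu$ of $\lambda_b$. This observation also appears in [Sh]. This proves (1).

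For (2), let $A=\overline{Kt^\lambda K}$. It is irreducible, with $\dim(A/I)=\langle2\rho,\lambda\rangle+\dim(K/I)$. By (1) and the density of regular semisimple elements, $\chi(A)\subset\mathfrak L[t^\lambda]$. The class $[t^\lambda]$ has defect zero.

By Proposition 3.2(b), every component of $X_\gamma^{\le\lambda}$ therefore has dimension at least $\langle\rho,\lambda\rangle+\delta(\gamma)$. The strata $X_\gamma^{\lambda'}$ with $\lambda'<\lambda$ have smaller dimension. This proves (2).

For (3), decompose the preimages of $X_\gamma^\lambda$ and $X_\lambda(b)$ into pieces as in the proof of Theorem C. The same indices $i$ give the pieces of maximal dimension on both sides.

By (Q3), each such index contributes exactly one $\mathbb J_b$-orbit of top-dimensional components. So by (Q4), there are $m_{\lambda\lambda_b}=m_{\lambda\mu}$ such indices.

For such an index, the stabilizer of a component is the parahoric of $\mathbb J_b$ of type $J_i$. The group $\mathbb J_b$ is the inner form, defined by $\xi_i$, of the centralizer of $\nu_{\xi_i}$ in $G'$. So by (Q4), $J_i$ is very special for $(M,\xi_i)$, where $M$ is the centralizer of $\nu_{\xi_i}$ in $G$.

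By Lemma 7.1 and Theorem B, each such index therefore contributes exactly one $S(F)$-orbit of top-dimensional components of $X_\gamma^\lambda$. By (2), there are no other components. This proves (3). ∎
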